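\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\up}[1]{^{\langle #1\rangle}}

\title[The least Gorenstein $h$-vector]{There is a least Gorenstein $h$-vector in every codimension and socle degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, among the $h$-vectors of graded artinian Gorenstein algebras of any given codimension and socle degree, one is smallest in all degrees at once, and we compute it. We also find every value that a given entry can take. This yields the complete classification of Gorenstein $h$-vectors of socle degrees 4 and 5, with no restriction on the codimension, and hence the exact value of Stanley's function $f(r)$ for all $r$. A strong form of the Full Perazzo Conjecture follows as well. No assumption is made on the characteristic.
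\end{abstract}

\maketitle

\section{Introduction}

How small can the $h$-vector of an artinian Gorenstein algebra of codimension $r$ and socle degree $e$ be? At the opposite extreme there is always a largest $h$-vector, that of the compressed algebras \cite{Ia,IK}. The question of lower bounds, which has content only for $e\ge 4$, goes back to Stanley's discovery \cite{St} of the nonunimodal Gorenstein $h$-vector $(1,13,12,13,1)$. Let $f_{e,d}(r)$ denote the least possible entry in degree $d$, and put $f(r)=f_{4,2}(r)$. Migliore, Nagel and Zanello proved Stanley's conjecture \cite{St2} that $f(r)\sim(6r)^{2/3}$ in \cite{MNZ1}, and found the leading asymptotic term of every $f_{e,d}(r)$ in \cite{MNZ2}. Exact values have been available only in special cases. As Bezerra, Gondim, Ilardi and Zappal\`a point out in \cite{BGIZ}, it was not even known whether a least $h$-vector always exists, that is, whether one algebra attains the minimum in all degrees.

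In socle degrees 4 and 5, computing $f_{e,2}(r)$ amounts to classifying all Gorenstein $h$-vectors, because the possible values of $h_2$ form an interval (see \cite{Za,PSZ}). Building on \cite{AS,BZ,MNZ1}, Migliore and Zanello \cite{MZ} carried out this classification for $e=4$, $r\le 17$ and for $e=5$, $r\le 25$, and showed in particular that Stanley's example is optimal. Ahn, Migliore and Shin \cite{AMS} then excluded $(1,19,17,19,1)$; see \cite{AS2} for related work in higher socle degree. In characteristic zero, the papers \cite{CGIZ,BGIZ} give $f(r)$ for $24\le r\le 27$ and $r=40$, and $f_{5,2}(r)$ for $r=m+\binom{m+3}{4}$ with $3\le m\le 10$. The values $f(21)$ and $f_{5,2}(26)$ were left undetermined.

The \emph{Full Perazzo Conjecture} (\cite{BGIZ}, Conjecture 2.6) concerns the codimensions $r=m+\binom{m+e-2}{e-1}$. It predicts that no Gorenstein $h$-vector lies strictly below that of the trivial extension of a truncated polynomial ring in $m$ variables. Besides the cases just listed, it is proved in \cite{BGIZ} for $m=3$. A general proof in characteristic zero is claimed in the preprint \cite{Ca}. We do not rely on that argument, which splits the set of forms that are not cones into several irreducible components, although this set is open in a projective space.

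Here we solve the problem for all $r$ and $e$. Theorem \ref{main} shows that a least Gorenstein $h$-vector exists, gives a formula for it, and determines the range of each entry. In socle degree 4 the answer reads as follows. If $r,a\ge 2$ and $\lfloor a/2\rfloor=\binom m2+j$ with $1\le j\le m$, then $(1,r,a,r,1)$ is Gorenstein if and only if
\[
a\le \binom{r+1}{2}\qquad\text{and}\qquad r-a\le \binom{m-1}{3}+\binom{j-1}{2}
\]
(Theorem \ref{four}). Theorem \ref{five} is the corresponding classification in socle degree 5. We also obtain that the full Perazzo $h$-vector is the least one in its codimension, which is stronger than being minimal (Corollary \ref{perazzo}).

The extremal algebras come from Stanley's trivial extensions, in the form used in \cite{MNZ2}; what is new is the lower bound. As in \cite{MNZ1,MNZ2,MZ}, we pass from $A$ to the Gorenstein algebra $A/(0:L)$, for a general linear form $L$, and we use the theorems of Macaulay and Green. We repeat this step until the socle degree is 3. There the $h$-vector $(1,r,r,1)$ carries no information, but we can bound the corank of multiplication by $L$ in terms of its rank (Proposition \ref{cubic}). Green's theorem then carries this bound back to socle degree $e$.

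Everything below is valid in arbitrary characteristic.

\section{Preliminary facts}

Throughout, $k$ is an infinite field and all algebras are standard graded $k$-algebras. An artinian algebra $A=A_0\oplus\dots\oplus A_e$ with $A_e\neq0$ has \emph{$h$-vector} $(h_0,\dots,h_e)$, where $h_i=\dim A_i$, \emph{codimension} $h_1$, and \emph{socle degree} $e$. It is \emph{Gorenstein} if $h_e=1$ and the multiplication pairings $A_i\times A_{e-i}\to A_e$ are perfect. In that case $h_i=h_{e-i}$, and for every nonzero $G\in A_i$ the algebra $A/(0:G)$ is Gorenstein of socle degree $e-i$. We compare $h$-vectors entry by entry. The word \emph{general} refers to a nonempty Zariski open set.

\begin{definition}
For positive integers $n$ and $i$, write
\[
n=\binom{n_i}{i}+\binom{n_{i-1}}{i-1}+\dots+\binom{n_t}{t},\qquad n_i>n_{i-1}>\dots>n_t\ge t\ge1 .
\]
This is the \emph{$i$-binomial expansion} of $n$ (\cite{BH}, Lemma 4.2.6). Put
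\[
(n_{(i)})^b_a=\sum_{j=t}^{i}\binom{n_j+b}{j+a},\qquad n\up{i}=(n_{(i)})^{+1}_{+1},
\]
where $\binom pq=0$ if $p<q$ or $q<0$. For $n=0$ both expressions are defined to be $0$. A sequence of nonnegative integers $(1,\gamma_1,\gamma_2,\dots)$ is an \emph{$O$-sequence} if $\gamma_{j+1}\le\gamma_j\up{j}$ for all $j\ge1$.
\end{definition}

The function $n\mapsto n\up{i}$ is increasing. To recall its combinatorial meaning, identify a monomial $z_{w_1}\cdots z_{w_j}$, where $w_1\ge\dots\ge w_j$, with the \emph{word} $w_1\cdots w_j$ of length $j$. Order words as in a dictionary, so that a word precedes its extensions. In a fixed degree this is the usual order of Macaulay's theorem; for instance, $z_1^2<z_2z_1<z_2^2<z_3z_1<\cdots$.

\begin{theorem}\label{MG}
\begin{itemize}
\item[(i)] {\em (Macaulay)} For $i\le s$, the divisors of degree $i$ of the first $N$ monomials of degree $s$ are the first $(N_{(s)})^{i-s}_{i-s}$ monomials of degree $i$. A sequence $(1,\gamma_1,\dots,\gamma_s)$ is an $O$-sequence if and only if the set formed by the first $\gamma_j$ monomials of each degree $j$ is closed under taking divisors.
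\item[(ii)] {\em (Green)} If $B$ is a standard graded algebra, $j\ge 1$, and $u\in B_1$ is general, then
\[
\dim B_{j+1}\le(\dim uB_j)\up{j}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
For (i), see \cite{BH}, Section 4.2, and \cite{BG}, Lemma 3.3. For (ii), let $n=\dim B_{j+1}$. Green's theorem (\cite{Gr}, Theorem 1, or \cite{BH}, Theorem 4.2.12) says that $\dim(B/uB)_{j+1}\le (n_{(j+1)})^{-1}_0$. By Pascal's identity, $\dim uB_j\ge (n_{(j+1)})^{-1}_{-1}$, and the right-hand side is the least integer $c$ with $n\le c\up{j}$ (\cite{BG}, Lemma 3.3).
\end{proof}

We now introduce the candidates for the least $h$-vector. Fix $e\ge4$ and set $s=e-1$.

\begin{definition}\label{defH}
For $N\ge0$ and $0\le i\le s$, let $b_i(N)=(N_{(s)})^{i-s}_{i-s}$. Given $r\ge1$, call $N$ \emph{admissible} if $N+b_1(N)\le r$. For admissible $N$, let $H(r,N)=(1,H_1,\dots,H_{e-1},1)$, where
\[
H_d=H_d(r,N)=b_d(N)+b_{e-d}(N)+r-N-b_1(N).
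\]
Let $N_0$ be the largest admissible integer. Let $N_1$ be the largest integer $\le N_0$ that is either $0$ or has no term of the form $\binom jj$ in its $s$-binomial expansion.
\end{definition}

These numbers have a convenient description. Let $M(N)$ be the set of the first $N$ monomials of degree $s$ in $z_0,z_1,z_2,\dots$. Setting $z_0=1$ preserves the order, and turns $M(N)$ into the set $\Gamma(N)$ of the first $N$ words of length $\le s$ in the letters $1,2,\dots$. For $s=3$ the list of these words begins
\[
\emptyset,\ 1,\ 11,\ 111,\ 2,\ 21,\ 211,\ 22,\ 221,\ 222,\ 3,\ \dots
\]
Let $g_j(N)$ be the number of words of length $j$ in $\Gamma(N)$. Deleting a letter moves a word earlier in the list, so $\Gamma(N)$ is closed under taking divisors. The divisors of degree $i$ of the members of $M(N)$ thus correspond to the words of length $\le i$ in $\Gamma(N)$, and Theorem \ref{MG}, (i) gives
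\begin{equation}\label{bg}
b_i(N)=g_0(N)+g_1(N)+\dots+g_i(N).
\end{equation}
In particular $b_i(N)$ is nondecreasing in $N$, and the admissible integers are $0,1,\dots,N_0$.

If $N=\sum_{j=t}^s\binom{a_j}{j}$ is the $s$-binomial expansion, then the last monomial of $M(N)$ is $z_{a_t-t}^{\,t}\prod_{j>t}z_{a_j-j+1}$. It is prime to $z_0$ exactly when $a_t>t$, that is, when $a_j>j$ for all $j$. Hence $N_1$ is the position of the last word of length $s$ in $\Gamma(N_0)$, or $0$ if there is no such word.

For $2\le d\le e/2$ and any sequence $\gamma$, put
\[
\Delta_d(\gamma)=\sum_{j=e-d+1}^{s}\gamma_j-\sum_{j=2}^{d}\gamma_j .
\]
Each of the two sums has $d-1$ terms. Writing $D_d(N)=\Delta_d(g(N))$, we get from \eqref{bg} that
\begin{equation}\label{HD}
D_d(N)=N+b_1(N)-b_d(N)-b_{e-d}(N),\qquad H_d(r,N)=r-D_d(N).
\end{equation}

The last result of this section collects two known constructions. The first is a trivial extension \cite{St} followed by the addition of new variables, as in \cite{MNZ2}. The second is the method of adding powers of linear forms \cite{Ia,Za}. We give the short proofs to make it clear that the characteristic plays no role.

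\begin{proposition}\label{exist}
\begin{itemize}
\item[(i)] For every admissible $N$, the vector $H(r,N)$ is a Gorenstein $h$-vector of codimension $r$.
\item[(ii)] Let $2\le d\le e/2$. The degree $d$ entries of the Gorenstein $h$-vectors of codimension $r$ and socle degree $e$ are exactly the integers from $f_{e,d}(r)$ to $\binom{r+d-1}{d}$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) We use inverse systems with the contraction action (\cite{IK}, Appendix A). Let $c=r-N-b_1(N)$ and, with new variables $y_\mu$ and $t_i$, let
\[
F=\sum_{\mu\in M(N)}y_\mu\,\mu+t_1^e+\dots+t_c^e .
\]
For $1\le d\le e-1$, the contractions of $F$ of degree $d$ are spanned by three families: the $b_d(N)$ divisors of degree $d$ of members of $M(N)$; the $b_{e-d}(N)$ forms $\sum_{\mu:\,\nu\mid\mu}y_\mu\,\mu/\nu$, one for each such divisor $\nu$ of degree $e-d$; and $t_1^d,\dots,t_c^d$. These forms have pairwise disjoint supports, so they are linearly independent.

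(ii) Let $R=k[x_1,\dots,x_r]$. A Gorenstein quotient of $R$ of socle degree $e$ is given by a nonzero linear functional $\varphi$ on $R_e$, and $h_i$ is the rank of the pairing $(f,g)\mapsto\varphi(fg)$ on $R_i\times R_{e-i}$. Take $\varphi$ with $h_1=r$ and $h_d=f_{e,d}(r)$, and let $q=\dim R_d=\binom{r+d-1}{d}$. Choose $q$ points of $k^r$ whose evaluation functionals $\mathrm{ev}_1,\dots,\mathrm{ev}_q$ are independent on $R_d$, and hence on $R_{e-d}$. Set $\varphi_i=\varphi+\lambda(\mathrm{ev}_1+\dots+\mathrm{ev}_i)$ for $0\le i\le q$. For all but finitely many $\lambda\in k$, every $\varphi_i$ has $h_1=r$, and $\varphi_q$ has $h_d=q$. Consecutive pairings differ by a pairing of rank one, so $h_d$ changes by at most 1 at each step.
\end{proof}

\section{Main Results}

We start in socle degree 3. In characteristic zero, the next proposition bounds the number of essential variables of a cubic form by the rank of its Hessian matrix. The Schur complement expansion that opens the proof is a classical device for spaces of matrices of bounded rank; see \cite{Fl,At}.

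\begin{proposition}\label{cubic}
Let $A$ be a Gorenstein algebra with $h$-vector $(1,r,r,1)$. Let $\rho$ be the rank of $\times L:A_1\to A_2$ for a general linear form $L$, and let $m=\lfloor\rho/2\rfloor$. If $r>\rho$, then $m\ge1$ and
\[
r-\rho\le\binom m2+1 .
\]
If the characteristic is not $2$, then $r-\rho\le\binom m2$.
\end{proposition}

\begin{proof}
Fix an isomorphism $\varphi:A_3\to k$. We first observe that, for any subspace $E\subseteq A_1$,
\begin{equation}\label{green2}
\dim E\le\binom{\dim uE+1}{2}\qquad\text{for general }u\in A_1 .
\end{equation}
Indeed, assume $E\ne0$ and let $B=A/(0:E)$. Then $B_2$ is dual to $E$, and $uB_1$ is the image of the transpose of $\times u:E\to A_2$. So $\dim uB_1=\dim uE$, and \eqref{green2} is Theorem \ref{MG}, (ii) with $j=1$.

Consider the symmetric bilinear form $\beta(v,w)=\varphi(Lvw)$ on $A_1$. Its radical is $K=\{x\in A_1: Lx=0\}$, of dimension $n=r-\rho$, and we may assume $n>0$. Choose a complement $W$ of $K$. Call a subspace of $W$ \emph{isotropic} if $\beta(v,w)=0$ for all its elements $v,w$. Since $\beta$ is nondegenerate on $W$, isotropic subspaces have dimension at most $m$.

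Let $u\in A_1$. With respect to $A_1=K\oplus W$, the form $\varphi((L+tu)vw)$ has matrix
\[
\begin{pmatrix} tP& tM\\ tM^{\top}& Q+tC\end{pmatrix},
\]
where $Q$ is invertible of size $\rho$. As $L$ has maximal rank, the minors of size $\rho+1$ vanish identically in $t$. So the Schur complement $tP-t^2M(Q+tC)^{-1}M^\top$ is zero. Expanding it as a power series in $t$, we obtain
\begin{equation}\label{schur}
P=0,\qquad M(Q^{-1}C)^iQ^{-1}M^\top=0\quad\text{for all }i\ge0 .
\end{equation}

The first identity says that $xu$ annihilates $K$ for every $x\in K$. The annihilator of $K$ in $A_2$ has dimension $\rho$ and contains $LW$, so it equals $LW$. Hence there is a unique element $x*u\in W$ with
\[
L\,(x*u)=xu .
\]
It is bilinear in $(x,u)$, and in coordinates $x*u=Q^{-1}M^\top x$. Put $U(u)=K*u$, so that $\dim U(u)=\dim uK$. The operator $T=Q^{-1}C$ on $W$ satisfies $\beta(Tv,w)=\varphi(uvw)$ for $v,w\in W$, so it is self-adjoint. The second identity in \eqref{schur} now reads
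\begin{equation}\label{iso}
\beta\big(T^i(x*u),\,y*u\big)=0\qquad\text{for all }x,y\in K,\ i\ge0 .
\end{equation}
Therefore $U(u)+TU(u)$ is isotropic.

Let $\sigma\le m$ be the maximal dimension of $U(u)$. By \eqref{green2} we have $n\le\binom{\sigma+1}{2}$, and so $m\ge\sigma\ge1$. If $\sigma\le m-1$, then $n\le\binom m2$ and we are done. From now on we assume $\sigma=m$, and we let $\Omega\subseteq A_1$ be the dense open set where $\dim U(u)=m$. For $u\in\Omega$, the space $U(u)$ is a maximal isotropic subspace.

\medskip
\noindent{\em Claim:} $xu^2=0$ for all $x\in K$ and $u\in A_1$. Equivalently, $\beta(U(u),u)=0$ for all $u$.

It suffices to treat $u\in\Omega$. Let $v=x*u$. We have $uv=L\cdot Tv$, because both sides pair in the same way with $W$, and both annihilate $K$: for $y\in K$, $\varphi(uvy)=\beta(v,y*u)=0$. By maximality $TU(u)\subseteq U(u)$, so $Tv=y*u$ for some $y\in K$, and thus $uv=yu$. It follows that $xu^2=Lvu=Lyu=0$, as claimed.

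\medskip
\noindent\underline{Case 1}: the characteristic is not 2. Polarizing the Claim gives $xA_2=0$ for all $x\in K$. So $K=0$, a contradiction.

\medskip
\noindent\underline{Case 2}: the characteristic is 2. Suppose that $n\ge\binom m2+2$. Since $n\le\binom{m+1}2$, we have $m\ge2$.

For $u\in\Omega$, the space $K_u=\{x\in K:xu=0\}$ has dimension $n-m\ge\binom{m-1}{2}+1$. By \eqref{green2}, there is a dense open set $\Omega_u\subseteq\Omega$ such that $\dim(K_u*v)\ge m-1$ for all $v\in\Omega_u$. Polarizing \eqref{iso} with $i=0$ gives
\[
\beta(x*u,y*v)+\beta(x*v,y*u)=0\qquad\text{for all }x,y\in K .
\]
Hence $K_u*v$ is orthogonal to $U(u)$. It is also isotropic, being contained in $U(v)$. By maximality it lies in $U(u)$, and so
\begin{equation}\label{meet}
\dim\big(U(u)\cap U(v)\big)\ge m-1\qquad\text{for all }u\in\Omega,\ v\in\Omega_u .
\end{equation}

Any fixed nonzero $z\in W$ lies outside $U(w)$ for general $w$, since $\beta(z,w)\neq0$ for general $w$, while $\beta(U(w),w)=0$ by the Claim. We can therefore choose, in this order, $u\in\Omega$; then $v\in\Omega_u$ with $U(v)\ne U(u)$; then a nonzero $z\in U(u)\cap U(v)$; and finally $w\in\Omega_u\cap\Omega_v$ with $z\notin U(w)$.

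As $\beta(z,z)=0$ and $U(w)$ is maximal isotropic, $z$ is not orthogonal to $U(w)$. So $Z=z^\perp\cap U(w)$ has dimension $m-1$. It contains both $U(u)\cap U(w)$ and $U(v)\cap U(w)$, and by \eqref{meet} it equals each of them. Thus $U(u)=Z+kz=U(v)$, a contradiction.
\end{proof}

\begin{remark}
The extra 1 is needed in characteristic 2, where $k[x,y,z]/(x^2,y^2,z^2)$ has $r=3$ and $\rho=2$. The end of the next proof shows why it has no effect on $h$-vectors.
\end{remark}

We now return to socle degree $e\ge4$, with $s=e-1$.

\begin{proposition}\label{chain}
Let $h$ be the $h$-vector of a Gorenstein algebra $A$ of codimension $r$ and socle degree $e$. Then either $h_d\ge r$ for all $2\le d\le e/2$, or there is an $O$-sequence $\gamma=(1,\gamma_1,\dots,\gamma_s)$ such that
\begin{equation}\label{budget}
2(1+\gamma_1)+\gamma_2+\dots+\gamma_s\le r
\end{equation}
and $h_d\ge r-\Delta_d(\gamma)$ for all $2\le d\le e/2$.
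\end{proposition}

\begin{proof}
For $0\le i\le e$ and general linear forms $L_1,\dots,L_i$, the product $L_1\cdots L_i$ is nonzero, and $A^{(i)}=A/(0:L_1\cdots L_i)$ is Gorenstein of socle degree $e-i$. Let $\rho(i,j)=\dim A^{(i)}_j$. This is the maximal rank on $A_j$ of a product of $i$ linear forms, so it does not depend on the general choice. For a further general linear form $L$ and $j\ge1$, put
\begin{equation}\label{defc}
c(i,j)=\dim\big(A^{(i)}/LA^{(i)}\big)_j=\rho(i,j)-\rho(i+1,j-1).
\end{equation}
Since $A^{(i+1)}$ is a quotient of $A^{(i)}$, we have
\begin{equation}\label{mono}
c(i,j)\ge c(i+1,j).
\end{equation}

For $1\le j\le s$, the algebra $A^{(s-j)}$ has socle degree $j+1$. Let $r_j$ be its codimension. By symmetry $r_j=\rho(s-j,1)=\rho(s-j,j)$, and $r_s=r$. Define
\[
n_j=c(s-j,j)=r_j-r_{j-1}\qquad(2\le j\le s),
\]
so that $r=r_1+n_2+\dots+n_s$.

Let $2\le d\le e/2$. Summing \eqref{defc}, we get
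\[
h_d=\rho(0,d)=\rho(d-1,1)+\sum_{i=0}^{d-2}c(i,d-i).
\]
Here $\rho(d-1,1)=r_{e-d}=r-(n_{e-d+1}+\dots+n_s)$, while \eqref{mono} gives $c(i,d-i)\ge c(s-d+i,d-i)=n_{d-i}$. Hence
\begin{equation}\label{hn}
h_d\ge r-\Delta_d(n).
\end{equation}

\medskip
\noindent{\em Claim:} $n_{j+1}\le n_j\up{j}$ for $2\le j\le s-1$.

Let $i=s-j-1$. Choose $L_1,\dots,L_i,L$ general and set $B=A^{(i)}/LA^{(i)}$, so that $\dim B_{j+1}=n_{j+1}$. Then choose a general $u\in A_1$. Multiplication by $u$ maps $A_j$ onto $uB_j$, and it kills the degree $j$ part of the ideal $(0:L_1\cdots L_iu)+(L)$. Since the tuple $(L_1,\dots,L_i,u,L)$ is general, that part has codimension $c(i+1,j)=n_j$ in $A_j$. So $\dim uB_j\le n_j$, and the Claim follows from Theorem \ref{MG}, (ii).

\medskip
If $n_2=0$, then all $n_j$ vanish by the Claim, and \eqref{hn} gives $h_d\ge r$. Assume $n_2>0$. The algebra $A^{(s-2)}$ has $h$-vector $(1,r_2,r_2,1)$, and a general linear form has rank $\rho(s-1,1)=r_1$ on its degree 1 part. Let $m=\lfloor r_1/2\rfloor$. Proposition \ref{cubic} gives $m\ge1$ and $n_2\le\binom m2+1$.

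Put $p_j=\binom{m+j-2}{j}$ for $j\ge1$, and define
\[
\gamma_1=p_1=m-1,\qquad \gamma_j=\min(n_j,p_j)\quad(2\le j\le s).
\]
Since $p_j\up{j}=p_{j+1}$, the Claim shows that $\gamma$ is an $O$-sequence. It satisfies \eqref{budget} because $2m\le r_1$.

Finally, let $\varepsilon_j=n_j-\gamma_j$. We have $n_2\le p_2+1$, and $(p_j+1)\up{j}=p_{j+1}+1$ for $j\ge2$. So the Claim shows that every $\varepsilon_j$ is 0 or 1, and also that $\varepsilon_j=0$ implies $\varepsilon_{j+1}=0$. Thus $\varepsilon_2\ge\dots\ge\varepsilon_s$, which gives $\Delta_d(\varepsilon)\le0$. Hence $\Delta_d(n)\le\Delta_d(\gamma)$, and \eqref{hn} completes the proof.
\end{proof}

The rest of the argument is combinatorial. The first lemma replaces $\gamma$ by one of the sequences $g(N)$, and the second shows that a single $N$ is best in all degrees.

\begin{lemma}\label{compress}
Let $\gamma=(1,\gamma_1,\dots,\gamma_s)$ be an $O$-sequence satisfying \eqref{budget}. Then there is an admissible $N$ with $\Delta_d(\gamma)\le D_d(N)$ for all $2\le d\le e/2$.
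\end{lemma}

\begin{proof}
Let $S=\gamma_2+\dots+\gamma_s$. If $S=0$, take $N=0$. Otherwise, let $w$ be the $S$-th word among those of length between 2 and $s$, and let $N$ be such that $w$ is the last word of $\Gamma(N)$. Write $g_j=g_j(N)$. Then $g_2+\dots+g_s=S$, and $g_1$ is the first letter $w_1$ of $w$.

Let $\Gamma$ consist of the first $\gamma_j$ words of each length $j$. It is closed under taking divisors, by Theorem \ref{MG}, (i). Since $\Gamma$ has $S$ words of length $\ge2$, one of them is $\ge w$, and therefore $\gamma_1\ge w_1=g_1$. By \eqref{bg} and \eqref{budget}, $N+b_1(N)=2(1+g_1)+S\le r$. So $N$ is admissible.

Next we show that
\begin{equation}\label{partial}
\gamma_2+\dots+\gamma_i\ge g_2+\dots+g_i\qquad(2\le i\le s).
\end{equation}
If this fails for some $i$, then $\Gamma$ has more words of length $>i$ than $\Gamma(N)$. So it contains a word $v>w$ of length $>i$. Let $x\in\Gamma(N)$ have length $j\le i$. Since $x<v$, we have $x\le v_1\cdots v_j$. The latter word divides $v$, so it lies in $\Gamma$, and hence so does $x$. Thus $g_j\le\gamma_j$ for all $j\le i$, a contradiction.

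As $\Delta_d(\gamma)=S-\sum_{j=2}^{e-d}\gamma_j-\sum_{j=2}^{d}\gamma_j$, and likewise for $g$, the lemma follows from \eqref{partial}.
\end{proof}

\begin{lemma}\label{runs}
There is $N^*\in\{N_0,N_1\}$ such that $D_d(N)\le D_d(N^*)$ for all admissible $N$ and all $2\le d\le e/2$.
\end{lemma}

\begin{proof}
Give a word of length $j$ the weight $\chi_d(j)$, equal to $-1$ if $2\le j\le d$, to $1$ if $e-d<j\le s$, and to $0$ otherwise. Then $D_d(N)$ is the total weight of $\Gamma(N)$. On the interval $[2,s]$ the function $\chi_d$ is nondecreasing and satisfies $\chi_d(e+1-j)=-\chi_d(j)$. So for $2\le\ell\le t\le s$,
\begin{equation}\label{sign}
2\sum_{j=\ell}^t\chi_d(j)=\sum_{j=\ell}^t\big(\chi_d(\ell+t-j)-\chi_d(e+1-j)\big)\quad
\begin{cases}\ge0&\text{if }\ell+t\ge e+1,\\ \le0&\text{if }\ell+t\le e+1.\end{cases}
\end{equation}
Notice that these conditions do not involve $d$.

The successor of a word $x$ of length $<s$ is $x1$. Hence the list of words splits into consecutive \emph{runs} $v,v1,v11,\dots$, along which the length grows by one at each step until it reaches $s$. Words of length 0 or 1 have weight zero and may be ignored. By \eqref{sign} with $t=s$, every final segment of a run has nonnegative weight. Since $N_1$ is $0$ or the end of a run, we get $D_d(N)\le D_d(N_1)$ for all $N\le N_1$.

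The words in positions $N_1+1,\dots,N_0$ belong to a single run. If none of them has length $\ge2$, take $N^*=N_1$. Otherwise, let $\ell,\ell+1,\dots,t$ be the lengths $\ge 2$ that occur among them. If $\ell+t\le e+1$, every initial segment of these words has weight $\le0$ by \eqref{sign}, and we take $N^*=N_1$. If $\ell+t>e+1$, every final segment has weight $\ge0$, and we take $N^*=N_0$.
\end{proof}

We can now prove our main theorem. The notation is that of Definition \ref{defH}.

\begin{theorem}\label{main}
Let $r\ge1$ and $e\ge4$. The vectors $H(r,N_0)$ and $H(r,N_1)$ are comparable; let $H$ be the smaller one. Then $H$ is a Gorenstein $h$-vector, and every Gorenstein $h$-vector $h$ of codimension $r$ and socle degree $e$ satisfies $h_d\ge H_d$ for all $d$.

In particular, for $2\le d\le e/2$,
\[
f_{e,d}(r)=\min\big\{H_d(r,N_0),\,H_d(r,N_1)\big\}=\min_{0\le N\le N_0}H_d(r,N),
\]
and the possible values of $h_d$ are exactly the integers from this number to $\binom{r+d-1}{d}$.
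\end{theorem}

\begin{proof}
By Proposition \ref{chain}, Lemma \ref{compress} and \eqref{HD}, there is an admissible $N$ with $h_d\ge H_d(r,N)$ for all $2\le d\le e/2$. (In the first alternative of Proposition \ref{chain}, take $N=0$.) By symmetry, $h\ge H(r,N)$. By Lemma \ref{runs} and \eqref{HD}, the vector $H(r,N^*)$ is the least of all the vectors $H(r,N)$, so it equals $H$ and $h\ge H$. The remaining assertions follow from Proposition \ref{exist}.
\end{proof}

\begin{corollary}\label{perazzo}
Let $m\ge2$, $e\ge4$ and $r=m+\binom{m+e-2}{e-1}$. The least Gorenstein $h$-vector of codimension $r$ and socle degree $e$ is the full Perazzo $h$-vector, given by
\[
H_d=\binom{m+d-1}{d}+\binom{m+e-d-1}{e-d}\qquad(1\le d\le e-1).
\]
In particular, the Full Perazzo Conjecture holds in every characteristic.
\end{corollary}

\begin{proof}
For $N=\binom{m+s-1}{s}$ we have $b_i(N)=\binom{m+i-1}{i}$. So $N+b_1(N)=r$, and $N_0=N_1=N$.
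\end{proof}

To write down the classifications in socle degrees 4 and 5, it is convenient to remove the admissibility condition from Theorem \ref{main}.

\begin{lemma}\label{invert}
We have $f_{e,2}(r)\le a$ if and only if there is an integer $N\ge0$ with
\[
b_2(N)+b_{e-2}(N)\le a\qquad\text{and}\qquad r-a\le D_2(N).
\]
\end{lemma}

\begin{proof}
If $f_{e,2}(r)\le a$, then $H_2(r,N)\le a$ for some admissible $N$, and this $N$ satisfies both inequalities. Conversely, let $N$ satisfy them. If $N$ is admissible, then $H_2(r,N)=r-D_2(N)\le a$. Otherwise $N\ge N_0+1$. Since $N_0+1$ is not admissible, \eqref{bg} gives
\[
r-N_0-b_1(N_0)\le b_1(N_0+1)-b_1(N_0)\le b_2(N_0+1)-b_2(N_0).
\]
Hence $H_2(r,N_0)\le b_2(N_0+1)+b_{e-2}(N_0)\le b_2(N)+b_{e-2}(N)\le a$.
\end{proof}

The lemma shows that $h_2=1$ occurs only for $r=1$, so in the next two theorems we assume $r,a\ge2$.

\begin{theorem}\label{four}
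Let $r,a\ge2$, and write $\lfloor a/2\rfloor=\binom m2+j$ with $1\le j\le m$. Then $(1,r,a,r,1)$ is a Gorenstein $h$-vector if and only if
\[
a\le\binom{r+1}{2}\qquad\text{and}\qquad r-a\le\binom{m-1}{3}+\binom{j-1}{2}.
\]
\end{theorem}

\begin{proof}
By Proposition \ref{exist}, (ii) and Lemma \ref{invert}, we must maximize $D_2(N)=N+b_1(N)-2b_2(N)$ subject to $b_2(N)\le\lfloor a/2\rfloor$. We have $D_2(0)=0$. Let $b=\binom p2+q$ with $1\le q\le p$. The $b$-th monomial of degree 2 in $z_0,z_1,\dots$ is $z_{p-1}z_{q-1}$. So the integers $N$ with $b_2(N)=b$ all have $b_1(N)=p$, and the largest of them is the position $\binom{p+1}{3}+\binom{q+1}{2}$ of $z_{p-1}z_{q-1}^2$. For that $N$,
\[
D_2(N)=\binom{p+1}{3}+\binom{q+1}{2}+p-2\binom p2-2q=\binom{p-1}{3}+\binom{q-1}{2}.
\]
This expression is nondecreasing in $q$, and takes the same value $\binom p3$ at $(p,p)$ and at $(p+1,1)$. It is therefore nondecreasing in $b$, and the maximum occurs at $b=\lfloor a/2\rfloor$.
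\end{proof}

\begin{theorem}\label{five}
Let $r,a\ge2$. Then $(1,r,a,a,r,1)$ is a Gorenstein $h$-vector if and only if $a\le\binom{r+1}{2}$ and there are integers $m\ge j\ge\ell\ge1$ such that
\begin{align*}
a&\ge\binom{m+1}{3}+\binom m2+\binom{j+1}{2}+\ell,\\
r-a&\le\binom{m+1}{4}-\binom m2+m+\binom j3-j+\binom\ell2 .
\end{align*}
\end{theorem}

\begin{proof}
Let $N\ge1$, and let $z_{m-1}z_{j-1}z_{\ell-1}$, with $m\ge j\ge\ell\ge1$, be the last cubic divisor of a member of $M(N)$. Then
\[
b_1(N)=m,\qquad b_2(N)=\binom m2+j,\qquad b_3(N)=\binom{m+1}{3}+\binom j2+\ell .
\]
Every such triple occurs, and the largest $N$ that gives it is the position $\binom{m+2}{4}+\binom{j+1}{3}+\binom{\ell+1}{2}$ of $z_{m-1}z_{j-1}z_{\ell-1}^2$. For that $N$, the right-hand sides in the statement are $b_2(N)+b_3(N)$ and $D_2(N)$. The condition $r\le a$, which corresponds to $N=0$, is covered by the triple $(1,1,1)$. Now apply Lemma \ref{invert} and Proposition \ref{exist}, (ii).
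\end{proof}

\begin{remark}
\begin{itemize}
\item[(i)] By Theorems \ref{four} and \ref{five}, a Gorenstein $h$-vector with $h_2=r-\delta$ exists exactly when $r$ is at least the number shown below.

\medskip
\begin{center}
\begin{tabular}{c|cccccccccc}
$\delta$ & 1&2&3&4&5&6&7&8&9&10\\ \hline
$e=4$ & 13&20&23&24&31&34&35&38&39&40\\
$e=5$ & 17&18&28&29&34&35&37&38&39&49
\end{tabular}
\end{center}
\medskip

\noindent In particular, none of the cases listed as open in \cite{MZ} is Gorenstein. These include $(1,21,18,21,1)$, $(1,22,19,22,1)$, $(1,26,23,23,26,1)$, $(1,27,24,24,27,1)$ and $(1,28,24,24,28,1)$.

\medskip
\item[(ii)] For $e=8$ and $r=125$ we have $N_0=N_1=120$, and the least Gorenstein $h$-vector is
\[
(1,125,95,77,71,77,95,125,1).
\]
The introduction of \cite{MNZ2} leaves open whether the middle entry of this vector can be lowered to 70. By Theorem \ref{main}, it cannot.

\medskip
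\item[(iii)] For $e\ge6$, Theorem \ref{main} gives the least $h$-vector and the range of each entry separately. It does not decide which vectors between the least one and the compressed one are Gorenstein.
\end{itemize}
\end{remark}

\begin{thebibliography}{99}

\bibitem{AMS} J. Ahn, J. Migliore and Y.S. Shin: \emph{Green's theorem and Gorenstein sequences}, J. Pure Appl. Algebra \textbf{222} (2018), 387--413.

\bibitem{AS} J. Ahn and Y.S. Shin: \emph{On Gorenstein sequences of socle degrees 4 and 5}, J. Pure Appl. Algebra \textbf{217} (2013), 854--862.

\bibitem{AS2} J. Ahn and Y.S. Shin: \emph{Nonunimodal Gorenstein sequences of higher socle degrees}, J. Algebra \textbf{477} (2017), 239--277.

\bibitem{At} M.D. Atkinson: \emph{Primitive spaces of matrices of bounded rank. II}, J. Austral. Math. Soc. Ser. A \textbf{34} (1983), 306--315.

\bibitem{BGIZ} L. Bezerra, R. Gondim, G. Ilardi and G. Zappal\`a: \emph{On minimal Gorenstein Hilbert functions}, Rev. Real Acad. Cienc. Exactas F\'is. Nat. Ser. A-Mat. \textbf{118} (2024), Paper No. 29; arXiv:2206.05572.

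\bibitem{BG} A.M. Bigatti and A.V. Geramita: \emph{Level algebras, lex segments and minimal Hilbert functions}, Comm. Algebra \textbf{31} (2003), 1427--1451.

\bibitem{BZ} M. Boij and F. Zanello: \emph{Some algebraic consequences of Green's hyperplane restriction theorems}, J. Pure Appl. Algebra \textbf{214} (2010), 1263--1270.

\bibitem{BH} W. Bruns and J. Herzog: ``Cohen-Macaulay rings,'' Revised Ed., Cambridge Studies in Advanced Math. \textbf{39}, Cambridge University Press, 1998.

\bibitem{Ca} A. Capasso: \emph{CW-complexes and minimal Hilbert vector of graded Artinian Gorenstein algebras}, preprint, arXiv:2502.13276.

\bibitem{CGIZ} A. Cerminara, R. Gondim, G. Ilardi and G. Zappal\`a: \emph{On the Hilbert function of Gorenstein algebras of socle degree four}, J. Pure Appl. Algebra \textbf{224} (2020), 106434.

\bibitem{Fl} H. Flanders: \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. \textbf{37} (1962), 10--16.

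\bibitem{Gr} M. Green: \emph{Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann}, in ``Algebraic curves and projective geometry (Trento, 1988),'' Lecture Notes in Math. \textbf{1389}, Springer, 1989, 76--86.

\bibitem{Ia} A. Iarrobino: \emph{Compressed algebras: Artin algebras having given socle degrees and maximal length}, Trans. Amer. Math. Soc. \textbf{285} (1984), 337--378.

\bibitem{IK} A. Iarrobino and V. Kanev: ``Power sums, Gorenstein algebras, and determinantal loci,'' Lecture Notes in Math. \textbf{1721}, Springer, 1999.

\bibitem{MNZ1} J. Migliore, U. Nagel and F. Zanello: \emph{On the degree two entry of a Gorenstein $h$-vector and a conjecture of Stanley}, Proc. Amer. Math. Soc. \textbf{136} (2008), 2755--2762.

\bibitem{MNZ2} J. Migliore, U. Nagel and F. Zanello: \emph{Bounds and asymptotic minimal growth for Gorenstein Hilbert functions}, J. Algebra \textbf{321} (2009), 1510--1521.

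\bibitem{MZ} J. Migliore and F. Zanello: \emph{Stanley's nonunimodal Gorenstein $h$-vector is optimal}, Proc. Amer. Math. Soc. \textbf{145} (2017), 1--9.

\bibitem{PSZ} S.G. Park, R.P. Stanley and F. Zanello: \emph{Proof of the Gorenstein Interval Conjecture in low socle degree}, J. Algebra \textbf{523} (2019), 192--200.

\bibitem{St} R.P. Stanley: \emph{Hilbert functions of graded algebras}, Adv. Math. \textbf{28} (1978), 57--83.

\bibitem{St2} R.P. Stanley: ``Combinatorics and Commutative Algebra,'' Second Ed., Progress in Mathematics \textbf{41}, Birkh\"auser, 1996.

\bibitem{Za} F. Zanello: \emph{Interval Conjectures for level Hilbert functions}, J. Algebra \textbf{321} (2009), 2705--2715.

\end{thebibliography}
\end{document}
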